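\documentclass[preprint,11pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{frontmatter}
\title{Nonexistence of Steady Co-rotating Vortices in Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a smooth convex planar domain cannot hold two separate steady vortices of the same sign, whatever their sizes, shapes and vorticity profiles, point vortices included. Under a local condition at stagnation points, every steady solution of the vortex-wave system with nonnegative vorticity consists of a single family of nested streamlines. No concentration, symmetry, stability or global relation between vorticity and stream function is assumed. The proof deforms the graph of the stream function through immersed surfaces that keep bounding a solid.
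\end{abstract}
\end{frontmatter}

\section{Introduction}

The vorticity $\omega$ of a planar ideal fluid with velocity $\mathbf v$ obeys the Euler equation
\begin{equation}
\partial_t\omega+\mathbf v\cdot\nabla\omega=0 .
\end{equation}
When part of the vorticity is concentrated at finitely many points, one is led to the vortex-wave system of Marchioro and Pulvirenti \cite{MP}. A bounded background vorticity is carried by the total velocity, and each point vortex moves with the total velocity minus its own singular part. See \cite{LM,Me} for the initial value problem.

In a bounded domain, steady solutions made of $k$ concentrated vortices are governed by the Kirchhoff-Routh function $\mathcal K_k$; see \cite{T,CPY}. Cao and Wang \cite{CW} constructed steady solutions of the vortex-wave system, with several small patches and several point vortices, near any strict local minimum of $\mathcal K_k$. They also recalled an obstruction due to Grossi and Takahashi \cite{GT}: in a convex domain, $\mathcal K_k$ has no critical point if $k\ge2$ and all strengths are positive. Hence sufficiently concentrated vortices of one sign cannot be in equilibrium there \cite{CGPY,WZ}. For vortices of finite size the shapes are unknown, there is no reduction to $\mathcal K_k$, and these arguments give no information.

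The aim of this paper is to show that the obstruction has nothing to do with concentration. We prove that two separate vortices of the same sign are never in equilibrium in a convex domain (Theorem \ref{A}). We also exclude multiple cells inside a background vorticity (Theorem \ref{B}). For example, every $C^1$ steady Euler flow with positive vorticity in a convex domain has a single family of nested streamlines.

The closest earlier results on flows of finite size use symmetry or an equation $-\Delta u=f(u)$ for the stream function. For symmetry of steady flows see \cite{GPSY,WZh}. A positive solution of the semilinear equation in a convex planar domain has one critical point if the domain is doubly symmetric \cite{GNN}, if the solution is semi-stable \cite{CC,DGM}, or if $f(u)=u^p$ with $p>1$ \cite{BCDT,CLPZZ}. Its level sets need not be convex \cite{HNS}. A flow with several vortices need not solve any single equation of this kind: each core has its own profile, as already happens in \cite{CW}.

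Our method is geometric. The momentum balance provides a map $Z$ of the fluid domain into the plane, the gradient of the Airy stress function (compare \cite{Sm}). We study the surfaces $(Z-cx,u)$ in $\mathbb R^3$ as $c$ increases from $-\infty$. In irrotational regions and for $c<0$ they are, up to a vertical scaling, minimal surfaces, and the family is the deformation of L\'opez and Ros \cite{LR}. That deformation was applied to convex boundaries in \cite{PR}, and a correspondence between vortices and minimal surfaces appears in \cite{Tr}.

With vorticity the surfaces need not stay embedded. We show that they keep bounding an immersed solid, in the sense of Alexandrov \cite{Al}. This only requires comparing points of the same streamline, which is why different cores may have different profiles. Convexity of the domain is used to close the surfaces from below. When $c$ approaches the Bernoulli value of the lowest stagnation point, the solid connects all cells above that point, so there is only one.

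Section 2 contains the setting and the main results. In Section 3 we construct the surfaces and the solids. Section 4 completes the proofs.

\section{Main results}
\subsection{Notations}

Let $D\subset\mathbb R^2$ be a bounded convex domain with smooth boundary, and let $G$ be the Dirichlet Green function of $-\Delta$ in $D$. We write $\nabla^\perp=(-\partial_2,\partial_1)$. A convex body is a compact convex set with interior. A set has length zero if it is $\mathcal H^1$-null; a relatively closed set of length zero does not separate a planar domain.

Besides linear elliptic theory \cite{GiT}, we use two published results for functions $v\in W^{2,q}_{loc}$, $q>2$, on a planar domain.
\begin{itemize}
\item The critical values of $v$ form a null set \cite{DP}.
\item (Hartman-Wintner \cite{HW}, see also \cite[Ch.~7]{Sc}.) Let $|\Delta v|\le C(|v|+|\nabla v|)$ locally, and $v\not\equiv0$. Then the points where $v=|\nabla v|=0$ are isolated. At each of them at least four nodal arcs meet, and $v$ has alternating signs in the sectors between them.
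\end{itemize}

\subsection{Steady vortex-wave system in bounded domains}

Let $\omega\in L^\infty(D)$, and let $p_1,\dots,p_l\in D$ be distinct points with strengths $\kappa_j$. We allow $l=0$, which gives the Euler equation. The total stream function is
\[
u=\int_DG(\cdot,y)\omega(y)\,dy+\sum_{j=1}^l\kappa_jG(p_j,\cdot).
\]
The following is the notion of weak solution used in \cite{CW}.

\begin{definition}
$(\omega,p_1,\dots,p_l)$ is a steady solution if
\begin{equation}\label{steady}
\begin{cases}
\int_D\omega\,\nabla u\cdot\nabla^\perp\phi\,dx=0,& \phi\in C_c^\infty(D),\\
\nabla\big(u+\frac{\kappa_j}{2\pi}\ln|x-p_j|\big)\big|_{x=p_j}=0,& j=1,\dots,l.
\end{cases}
\end{equation}
\end{definition}

We consider steady solutions of one sign:
\begin{equation}\label{sign}
\omega\ge0,\qquad \kappa_j>0,\qquad u\not\equiv0 .
\end{equation}
We put $u(p_j)=+\infty$. A stagnation point is a critical point of $u$ in $D\setminus\{p_1,\dots,p_l\}$.

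\subsection{Main results}

\begin{theorem}\label{A}
Consider a steady solution satisfying \eqref{sign}. Let $E_1,\dots,E_k\subset D$ be disjoint compact sets whose union contains $\operatorname{supp}\omega$ and all the $p_j$. Suppose that each $E_i$ carries positive circulation, and that either $E_i$ is one of the points $p_j$, or $u$ is a finite constant on $\partial E_i$. Then $k=1$.
\end{theorem}

\begin{theorem}\label{B}
Consider a steady solution satisfying \eqref{sign}. Suppose that each stagnation point $x$ with $u(x)<\sup u$ has a neighborhood in which
\begin{equation}\label{R}
\text{either}\quad u\in C^2\ \text{ and }\ \omega>0,\qquad\text{or}\quad \omega\le C|u-u(x)| .
\end{equation}
Then there is no such stagnation point. Consequently $l\le1$, the set $\{u=t\}$ is a single Jordan curve for $0\le t<\sup u$, and $\omega$ is a function of $u$ on $\{u<\sup u\}$.
\end{theorem}

\begin{remark}
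In Theorem \ref{A} the vorticity inside the $E_i$ is an arbitrary nonnegative bounded function. The configurations of \cite{CW} with strengths of one sign are thus excluded in convex domains for every size of the patches. When all $E_i$ are points we recover the nonexistence result of \cite{GT}.
\end{remark}

\begin{remark}
Condition \eqref{R} holds if near each stagnation point $\omega$ is a Lipschitz function of $u$, which may depend on the point. In particular it holds if $\omega$ is constant near each stagnation point. We do not know whether \eqref{R} can be dropped from the statement on the level sets. Proposition \ref{key} below, from which both theorems follow, does not use it.
\end{remark}

\begin{remark}
The sign of $\omega$ cannot be replaced by that of $u$. In a disc, take a radial positive stream function that is constant near the center, and add two radial bumps with disjoint supports in that region. The result is a smooth steady flow with two cells.
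\end{remark}

\section{Deformation of the flow}

From now on \eqref{steady} and \eqref{sign} hold. Then $u$ is positive and superharmonic. Away from the $p_j$ it is $W^{2,q}$ and $C^{1,\alpha}$ up to $\partial D$, for all $q<\infty$ and $\alpha<1$. There are no stagnation points near $\partial D$, by Hopf's lemma, nor near the $p_j$. By the minimum principle, each component of a regular level set is a Jordan curve with $u$ larger inside. We call it a streamline.

Let $t_*$ be the least value of $u$ at a stagnation point, with $t_*=\infty$ if there is none. For $0\le t<t_*$, the set $\gamma_t=\{u=t\}$ is one streamline. In this section $t_*<\infty$, and we put
\[
\mathcal A=\{0<u<t_*\},\qquad U=\{u>t_*\},\qquad \mathcal C=\{u=t_*,\ \nabla u=0\}.
\]
The set $\mathcal A$ is an annulus.

\subsection{The pressure and the surfaces}

Let $g=|\nabla u|$. Where $g>0$ write
\[
\nu=-\nabla u/g=(\cos\theta,\sin\theta),\qquad \tau=(-\sin\theta,\cos\theta),\qquad ds=\tau\cdot dx .
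\]
By \eqref{steady} there is a function $B$ with $\nabla B=\omega\nabla u$. Near a point where $g>0$ we have $B=F(u)$, with $F$ Lipschitz and $F'(u)=\omega\ge0$. In particular $B$ is constant on each streamline. A single function $F$ serves on $\overline{\mathcal A}$. We normalize $F(0)=0$ and set
\[
c_*=F(t_*),\qquad P=B+\tfrac12g^2 .
\]
Thus $-P$ is the pressure. From $\nabla P=(\nabla^2u-\Delta u\,I)\nabla u$ we get, where $g>0$,
\begin{equation}\label{CR}
\nabla P=g^2\nabla^\perp\theta,\qquad \operatorname{div}(g^2\nabla\theta)=0,\qquad \operatorname{div}(g^{-2}\nabla P)=0 .
\end{equation}
By Schauder theory, $\theta$ and $P$ are $C^{1,\alpha}$ there, up to $\partial D$. Hence $g^2=2(P-B)$ and $\nabla u$ are locally Lipschitz there. The curvature of a streamline is $\partial_\tau\theta$, and it is nonnegative on $\partial D$.

Applying the Schauder estimates on rescaled annuli around $p_j$, we see that the streamlines near $p_j$ are strictly convex. Fix $M>t_*+1$ so large that $\{u\ge M-1\}$ consists of $l$ small discs around the $p_j$, foliated by such streamlines.

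\begin{lemma}\label{Bern}
$B=c_*$ on $\{u=t_*\}$, and $B\ge c_*$ on $\{t_*\le u\le M\}$.
\end{lemma}
\begin{proof}
A point with $u=t_*$ that is not in $\overline{\mathcal A}$ is a local minimum, so $u$ and $B$ are constant near it. This gives the first claim. Let $b=(c_*-B)_+$ and $O=\{t_*<u<M\}$. Then
\[
-\int_{O\cap\{b>0\}}\omega g^2=\int_O\nabla b\cdot\nabla u=\int_O\omega b+\int_{\{u=M\}}bg\ge0 .
\]
So $\nabla b=0$ in $O$, and $b=0$.
\end{proof}

The rows of the matrix $PI-\nabla u\otimes\nabla u$ are curl free away from the $p_j$. Their periods around $p_j$ vanish: integrate over a circle of radius $r\to0$, and use $B=O(|\ln r|)$ and the second equation in \eqref{steady}. So this matrix is the derivative of a $C^1$ map $Z$. For $c\in\mathbb R$ put
\[
Z_c(x)=Z(x)-cx,\qquad S_c=(Z_c,u).
\]
We only use $S_c$ on $\{u\le M\}$. Where $g>0$,
\begin{equation}\label{dZ}
dZ_c=(P-c)\,\tau\,ds+w\,\nu\,du,\qquad w=\frac g2-\frac{B-c}{g}.
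\end{equation}
The map $S_c$ is an immersion on $\{P>c\}$, including at stagnation points. We call
\[
N=\big(-\nabla u,\ B-c-\tfrac12g^2\big)
\]
its outer normal. We say that a surface faces down where the third component of its outer normal is negative. For $c<c_*$, the set $\{P>c\}$ contains $\{B\ge c\}\supset\{t_*\le u\le M\}$. A streamline in $\{P>c\}$ is mapped by $Z_c$ to a closed curve with the same tangent $\tau$, hence with rotation number one.

\subsection{The pressure below the first stagnation level}

\begin{lemma}\label{lips}
If $x^0\in\mathcal A$ and $P(x^0)<c_*$, then $\nabla P(x^0)+\lambda\nabla u(x^0)\ne0$ for all $\lambda\ge0$.
\end{lemma}
\begin{proof}
Suppose the contrary. We compare with a radial or parallel flow. Solve
\[
q'=-2\mu(q-F),\qquad \mu'=\frac{\mu F'}{2(q-F)},
\]
with $q=P(x^0)$ and $\mu=\lambda/g(x^0)^2$ at $t=u(x^0)$. As long as $q>F$, the function $q$ is nonincreasing, and $\mu\ge0$ is nondecreasing. Since $P(x^0)<c_*$, the solution exists on an interval $[0,t_1)$ with $t_1<t_*$, and $q-F\to0$ at $t_1$.

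On $\{u<t_1\}$ let $v=P-q(u)$. Then $v=|\nabla v|=0$ at $x^0$, and $v>0$ on a collar of $\gamma_{t_1}$. Since $g^2=2v+2(q-F)$, the field $V=g^{-2}\nabla P+\mu\nabla u$ satisfies
\[
V=g^{-2}(\nabla v+2\mu v\nabla u),\qquad \operatorname{div}V=\mu'g^2-\mu F'=2\mu'v .
\]
So the Hartman-Wintner theorem applies to $v$. On $\partial D$, convexity gives $V\cdot\nu=-\partial_\tau\theta-\mu g\le0$.

Let $\Omega$ be a nodal domain of $v$ in $\{0<u<t_1\}$. Suppose that either $v>0$ in $\Omega$ and $\Omega$ does not contain the collar, or $v<0$ in $\Omega$ and $\overline\Omega\subset D$. Test the equation with $\min(|v|/\varepsilon,1)\mathbf 1_\Omega$. The signs of $\mu'$ and of $V\cdot\nu$ give
\[
\frac1\varepsilon\int_{\Omega\cap\{|v|<\varepsilon\}}g^{-2}|\nabla v|^2\le C\,\big|\Omega\cap\{|v|<\varepsilon\}\big|\to0 .
\]
This is impossible, because $\partial\Omega$ contains a nodal arc on which $\nabla v\neq0$.

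Hence $\{v>0\}$ is connected. Join two positive sectors at $x^0$ within this set. We obtain a Jordan curve that encloses a negative sector, and with it a negative nodal domain whose closure lies in $D$. This has just been excluded.
\end{proof}

For $0<c\le c_*$ define
\[
t_c=\min\{t:F(t)=c\},\qquad \rho_c(t)=\int_t^{t_*}\sqrt{2(c-F)_+},\qquad Y_c=Z_c+\rho_c(u)\nu .
\]
Let $0<c<c_*$. A \emph{base curve} is a piecewise $C^1$ Jordan curve $\beta\subset\{0<u<t_c\}$ that surrounds $\gamma_{t_c}$ and has two properties:
\begin{itemize}
\item $P>c$ on the closed region $D_\beta$ bounded by $\beta$;
\item $Z_c$ maps $\beta$ homeomorphically onto the boundary of a convex body $K_\beta$.
\end{itemize}
Between $\beta$ and $\gamma_{t_c}$, the map $Z_c$ is an orientation-reversing immersion. So $Z_c(\beta)$ has rotation number one, and near $\beta$ the region $D_\beta$ is mapped to the outside of $K_\beta$.

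\begin{lemma}\label{base}
Let $0<c<c_*$.
\begin{enumerate}
\item[(i)] If $x,x'\in D$ and $P(x)=P(x')=c$, then $(Y_c(x')-Y_c(x))\cdot\nu(x)\le0$.
\item[(ii)] There is a base curve $\beta$ with the following property. If a path in $\{u\le t_c\}$ joins a point $x\in D$ with $P(x)=c$ to $D_\beta$, then its image under $Z_c$ has length at least $\rho_c(u(x))$. Given finitely many points $x^i\in D$ with $P(x^i)=c$, we can also arrange that $Y_c(x^i)\in K_\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\rho=\rho_c(u)$ and $g_c=\sqrt{2(c-F(u))}$. On $\{u\le t_c\}$ we have $P-c=(g^2-g_c^2)/2$ and $w=(g^2+g_c^2)/2g$. Put $\alpha=g_c/w$. Then $\alpha\le1$, with equality exactly where $P=c$, and
\begin{equation}\label{dY}
|d\rho|\le\alpha|dZ_c|,\qquad dY_c=\big[(P-c)\,ds+\rho\,d\theta\big]\tau+\frac{(g-g_c)^2}{2g}\,\nu\,du .
\end{equation}
Choose $t'<t_c$ such that $P>c$ and $\alpha\le1/2$ on $\{t'\le u\le t_c\}$. Let $\eta=\rho_c(t')>0$.

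\emph{Step 1: an almost convex curve.} Let $\delta\in(0,t')$ be smaller than the values of $u$ at the given points, and fix $c'\in(c,c_*)$. By Lemma \ref{lips} and a partition of unity, there is a smooth vector field on $\{\delta/2\le u\le t_c\}$ along which $u$ has positive derivative, and $P$ has positive derivative wherever $P\le c'$. Each trajectory crosses the boundary $\Gamma$ of $\{u>\delta,\ P>c\}$ exactly once. So $\Gamma$ is a Lipschitz Jordan curve. Orient it counterclockwise.

Almost everywhere on $\Gamma$ one of two cases occurs.
\begin{itemize}
\item $\Gamma$ follows $\{P=c\}$. Then $g=g_c$, and $d\theta>0$ by \eqref{CR}.
\item $\Gamma$ follows $\gamma_\delta$. Then $du=0$, $P\ge c$, $ds>0$ and $d\theta\ge-o(1)\,ds$ as $\delta\to0$, because $D$ is convex.
\end{itemize}
Thus $dY_c=\tau\,dm$ on $\Gamma$, where the measure $dm$ has bounded mass. The negative parts of $dm$ and $d\theta$ have mass $o(1)$, and $\int_\Gamma d\theta=2\pi$.

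Given $x,x'\in\Gamma$, integrate $\tau\cdot\nu(x)=\sin(\theta(x)-\theta)$ against $dm$ over an arc between them on which $\theta$ increases by at most $\pi$. We get
\begin{equation}\label{supp}
(Y_c(x')-Y_c(x))\cdot\nu(x)\le o(1)
\end{equation}
uniformly on $\Gamma$. Letting $\delta\to0$ proves (i). Now fix $\delta$ so that the right side of \eqref{supp} is below $\eta/16$. Let $K$ be the convex hull of $Y_c(\Gamma)$.

\emph{Step 2: a distance function.} For small $\varepsilon>0$, the set
\[
\sigma=\{u>\delta,\ (u-\delta)(P-c)=\varepsilon\}
\]
is a $C^1$ Jordan curve transversal to the vector field. It tends to $\Gamma$ as $\varepsilon\to0$. On the closed annulus $A$ between $\sigma$ and $\gamma_{t_c}$, the map $Z_c$ is an immersion. Let $d_A$ be the length metric it induces, and define
\[
\varphi(y)=\min_{x\in\sigma}\big(d_A(x,y)-\rho(x)\big),\qquad y\in A .
\]
Then $\varphi<0$ on $\sigma$. By \eqref{dY} and the choice of $t'$, we have $\varphi\ge\eta$ on $\gamma_{t_c}$.

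Let $0<\varphi(y)<\eta$. A minimizing path for $\varphi(y)$ does not touch $\gamma_{t_c}$. Since $\rho$ is $1$-Lipschitz, we may assume that it meets $\sigma$ only at its initial point $x$. Its image is then a straight segment, with unit direction $e$, and
\begin{equation}\label{seg}
Z_c(y)=Z_c(x)+(\rho(x)+\varphi(y))\,e .
\end{equation}
We claim that $|e-\nu(x)|\to0$ uniformly as $\varepsilon\to0$.

Use $Z_c$ as a local chart. In this chart $\nabla\rho=-\alpha\nu$. Let $n$ be the inner unit normal of $A$ at $x$. Blow up at $x$, so that $A$ becomes a half-plane, and vary $x$ along the boundary. Minimality shows that $e-\alpha\nu$ is parallel to $n$. Since $\alpha<1$ and $e\cdot n\ge0$, we have $e=\alpha\nu+bn$ with $b>0$. By \eqref{dZ}, $n$ is a positive multiple of
\[
\frac{\xi\cdot\tau}{P-c}\,\tau-\frac{\xi\cdot\nu}{gw}\,\nu,
\]
where $\xi$ is the unit vector in the direction of $(P-c)\nabla u+(u-\delta)\nabla P$.

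Take a sequence $\varepsilon\to0$ along which $\xi$ converges and $x$ tends to a point of $\Gamma$. If $P>c$ at that point, then $\xi\to-\nu$, so $n\to\nu$ and $e\to\nu$. If $P=c$ there, then $\alpha\to1$, and the limit of $\xi$ differs from $\nu$ by Lemma \ref{lips}. Hence $\liminf n\cdot\nu\ge0$. The identity $1=\alpha^2+2\alpha b\,n\cdot\nu+b^2$ then forces $b\to0$. This proves the claim.

\emph{Step 3: the base curve.} By \eqref{supp}, \eqref{seg} and the claim, for small $\varepsilon$,
\[
|\operatorname{dist}(Z_c(y),K)-\varphi(y)|<\eta/8\qquad\text{whenever } 0<\varphi(y)<\eta .
\]
So $\{0<\varphi<\eta,\ \operatorname{dist}(Z_c,K)=\eta/2\}$ is a compact $C^1$ one-manifold that separates $\sigma$ from $\gamma_{t_c}$. One of its components $\beta$ surrounds $\gamma_{t_c}$. The map $Z_c$ is a covering from $\beta$ onto the convex curve $\{\operatorname{dist}(\cdot,K)=\eta/2\}$. The degree is one, since $Z_c(\beta)$ and $Z_c(\gamma_{t_c})$ have the same rotation number. Thus $\beta$ is a base curve, and $K_\beta\supset K$.

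Finally, a path as in (ii) crosses $\sigma$ for a last time, at some $x'$, before it first meets $\beta$. The image of the part before $x'$ has length at least $\rho(x)-\rho(x')$. The image of the rest has length at least $\rho(x')$, since $\varphi>0$ on $\beta$.
\end{proof}

\subsection{Closing and filling the surfaces}

Let $c<c_*$ and $c_0=\min_{\partial D}P>0$. A \emph{closure} of $S_c$ is a co-oriented $C^1$ immersed sphere obtained in one of two ways.
\begin{enumerate}
\item[(I)] Let $c<c_0$. Then $P>c$ throughout, by the minimum principle in $\mathcal A$, and $Z_c(\partial D)$ is a convex curve by \eqref{dZ}. Attach to $S_c$ an embedded disc whose interior lies in $\{z_3<0\}$.
\item[(II)] Let $c>0$. Restrict $S_c$ to $D_\beta$ for a base curve $\beta$. Attach the graph over $K_\beta$ of a function smaller than $t_c$.
\end{enumerate}
In both cases we also attach, along each of the $l$ convex curves at height $M$, an embedded disc whose interior lies in $\{z_3>M\}$. Every $c<c_*$ admits a closure. A closure of type II faces down at all heights up to $t_c$.

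A \emph{filling} of a co-oriented immersion $\iota:\Sigma\to\mathbb R^3$ of the sphere is a compact connected $3$-manifold $W$ with $\partial W=\Sigma$, together with an extension $I:W\to\mathbb R^3$ of $\iota$. We require that $I$ is a local homeomorphism in the interior, and maps a neighborhood of each boundary point homeomorphically onto the inner side of the corresponding sheet. Pulling back the Euclidean metric gives a length metric on $W$. We use two elementary facts.
\begin{enumerate}
\item[(F1)] Suppose a horizontal plane meets a closure only in images of streamlines. Then each component of the corresponding slice of a filling is a disc bounded by exactly one of them. Indeed, its Euler characteristic is the sum of the rotation numbers of its boundary curves, and each of these is one.
\item[(F2)] Suppose a compact connected $n$-manifold is immersed in $\mathbb R^n$, $n=2,3$. Suppose each boundary component is embedded, with the manifold locally on its bounded side. Then there is one boundary component, and the manifold is embedded. Indeed, gluing in the unbounded sides gives a covering of the $n$-sphere.
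\end{enumerate}

\begin{lemma}\label{cont}
Let $\iota_n\to\iota$ in $C^1$ be co-oriented immersions of $\Sigma$, and let $\iota_n$ have a filling $W_n$ with metric $d_n$. After passing to a subsequence, $d_n$ converges uniformly on $\Sigma\times\Sigma$ to a pseudometric $d$.
\begin{enumerate}
\item[(i)] If $d$ is a metric, then every immersion $C^1$-close to $\iota$ has a filling.
\item[(ii)] Let $d(\xi,\xi')=0$ with $\xi\neq\xi'$. Then $\iota(\xi)=\iota(\xi')$, the outer normals there are opposite, and in a small ball $V$ around this point the outer sides of the two sheets are disjoint. For large $n$, the part of $V$ between the corresponding sheets of $\iota_n$ is the homeomorphic image of a subset of $W_n$ bounded by these sheets.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a smooth metric $d_\Sigma$ on $\Sigma$. We have $|\iota_n(\xi)-\iota_n(\xi')|\le d_n(\xi,\xi')\le Cd_\Sigma(\xi,\xi')$. This gives the convergent subsequence.

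(i) We have $d_\Sigma\le Cd_n$ for large $n$, with $C$ independent of $n$. For nearby points this holds because $\iota$ is an immersion, and for the others because $d>0$. Let $\iota'$ be close to $\iota$. Then $\iota'-\iota_n$ has a small Lipschitz constant for $d_n$. Extend it to $W_n$, coordinate by coordinate, with the same constant, and add the extension to $I_n$. Locally $W_n$ is a ball or a $C^1$ half-ball, on which $d_n$ is at most twice the Euclidean distance. There the new map is the identity plus a contraction. So it is a filling of $\iota'$.

(ii) Choose $V$ so small that, for large $n$, the surface $\iota_n$ meets $V$ in a fixed finite number of almost flat discs. Their limits all pass through the center of $V$. For large $n$, the points $\xi$ and $\xi'$ lie in the same component $W'$ of $I_n^{-1}(V)$. Along each boundary sheet of $W'$, glue in the outer side of that sheet in $V$. The result is a connected covering of $V$, hence a copy of $V$.

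So $W'$ is embedded, and the outer sides of its boundary sheets are pairwise disjoint. In the limit, the normals at $\xi$ and $\xi'$ must be opposite. For large $n$ there is then no room for a third boundary sheet.
\end{proof}

\begin{lemma}\label{fill}
For every $c<c_*$, every closure of $S_c$ has a filling.
\end{lemma}
\begin{proof}
\emph{Step 1: no contact.} Consider a $C^1$-continuous family of closures, with $c$ varying continuously and with the parts $S_c$ parametrized by points of $D$. We show that along any convergent sequence of members having fillings, the pseudometric $d$ of Lemma \ref{cont} is a metric. By Lemma \ref{cont}(i), the set of members having a filling is then open and closed.

Suppose $d$ is not a metric. The set of pairs $\xi\ne\xi'$ with $d(\xi,\xi')=0$ is compact. Choose a pair of greatest height $t$.

We first locate this pair. By (F1) and (F2), the $l$ upper discs lie in different components of the part of $W_n$ above height $M-1$. Each is embedded, so $t<M$. In type I there is no double point at height $\le0$. In type II there are no opposite normals at height $\le t_c$. Therefore $\xi,\xi'$ come from points $x,x'$ of $D$.

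At one of them the surface does not face down, so $B>c$ there. Then $B>c$ at both: use $B=F(t)$ if $t<t_*$, and Lemma \ref{Bern} otherwise. The normal is vertical only at stagnation points, where it points up. So $x,x'$ are not stagnation points. After a rotation, $\nu(x)=(1,0)=-\nu(x')$.

Let $t''$ be a regular value near $t$. By Lemma \ref{cont}(ii), a horizontal segment in $W_n$ joins the two sheets at height $t''$. By (F1), the arcs of $\{u=t''\}$ near $x$ and near $x'$ belong to the same streamline. Regular values are dense, so $B$ is the same function $F(u)$ near $x$ and near $x'$. Put $a=F(z_3)-c>0$.

Write the sheet through $\xi$ as $z_1=\zeta(z_2,z_3)$. By \eqref{dZ},
\[
\zeta_2=-\tan\theta,\qquad \zeta_3=\frac{w}{\cos\theta},\qquad dx_2=\frac{dz_2-g\sin\theta\,dz_3}{P-c}.
\]
Let $E=g/2+a/g$, so that $E^2=w^2+2a$. Let $J=\sqrt{\zeta_3^2+2a(1+\zeta_2^2)}=E/\cos\theta$. Then
\[
\frac1{P-c}=\frac1{2a}\Big(1-\frac{\zeta_3}J\Big),\qquad \frac{g\sin\theta}{P-c}=-\frac{\zeta_2}J .
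\]
Since $dx_2$ is closed, we obtain in the weak sense
\begin{equation}\label{M}
\mathcal M\zeta:=\partial_2\Big(\frac{\zeta_2}J\Big)+\partial_3\Big(\frac{\zeta_3}{2aJ}\Big)=-\frac{F'}{2a^2}\le0 .
\end{equation}
The operator $\mathcal M$ is elliptic and odd, and its coefficients do not depend on $\zeta$ itself. Rotating by $\pi$, we find that the other sheet $z_1=\tilde\zeta$ satisfies $\mathcal M\tilde\zeta\ge0$.

The outer sides $\{z_1>\zeta\}$ and $\{z_1<\tilde\zeta\}$ are disjoint, so $\zeta\ge\tilde\zeta$, with equality at one point. By the strong maximum principle the sheets coincide near that point. Lemma \ref{cont}(ii) then gives pairs with $d=0$ above height $t$, a contradiction.

\emph{Step 2: for fixed $c$, if one closure has a filling, then all do.} By (F1) and (F2), the part of a filling above height $M$ consists of embedded balls. So does the part below height $0$ in type I. Hence the attached embedded discs can be exchanged freely.

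Two graphs over the same $K_\beta$ are joined by linear interpolation, and Step 1 applies. If $D_{\beta'}\subset D_\beta$, a closure built on $\beta$ is also one built on $\beta'$. Indeed, its part outside $D_{\beta'}$ faces down and projects injectively, by (F2).

Now let $\beta_1,\beta_2$ be any base curves. Enlarge $K_{\beta_1},K_{\beta_2}$ slightly to convex polygons with transversal boundaries, and lift these by $Z_c$. This gives base curves $\beta_i'$ with $D_{\beta_i'}\subset D_{\beta_i}$. Let $\beta$ be the outer boundary of $D_{\beta_1'}\cup D_{\beta_2'}$. We have $P>c$ inside $\beta$, by the minimum principle. Near each corner, $Z_c(\beta)$ bounds an intersection of two half-planes. So it is a locally convex polygon with rotation number one, hence convex. Thus $\beta$ is a base curve enclosing both $\beta_i'$, and it links the two kinds of closure.

Finally, let $0<c<c_0$. A closure of type I whose lower disc is a graph is also of type II: lift a convex curve slightly larger than $Z_c(\partial D)$.

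\emph{Step 3: continuation.} Given $c<c_*$, take a closure $\iota_c$. In type II, choose it to agree with $S_c$ on a neighborhood of $\beta$. Let $\chi:\Sigma\to\mathbb R^2$ be a $C^1$ extension of the map $x$ from the part where $\iota_c=S_c$. For $c'$ near $c$,
\[
\iota_{c'}=\iota_c-(c'-c)(\chi,0)
\]
is a closure of $S_{c'}$. In type II, its base curve is the lift of $\partial K_\beta$ by $Z_{c'}$ near $\beta$. By Steps 1 and 2, the set of $c$ whose closures have fillings is open and closed in $(-\infty,c_*)$.

As $c\to-\infty$, the map $Z_c/|c|$ tends to the identity in $C^1$. So for very negative $c$ there is an embedded closure, and it bounds a solid.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}

We begin with a dichotomy. Suppose $t_*<\infty$ and $U\ne\varnothing$. By Hopf's lemma, each component of $U$ has a boundary point with $g>0$, and near it $P>c_*$. Either $P>c_*$ throughout $\mathcal A$, or, by the strong maximum principle, $P-c_*$ changes sign in $\mathcal A$.

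In the second case $c_*>0$, and by Hartman-Wintner there is a point of $\mathcal A$ with $P=c_*$ and $\nabla P\ne0$. By \eqref{CR}, $(\theta,P)$ are coordinates near it. On $\{P=c_*\}$ we have $dY_{c_*}=\rho_{c_*}\tau\,d\theta$ with $\rho_{c_*}>0$. Fixing three values of $\theta$, we get points $x^1(c),x^2(c),x^3(c)$ on $\{P=c\}$ such that
\begin{equation}\label{three}
Y_c(x^i(c))\ \text{ converge to three non-collinear points as } c\uparrow c_* .
\end{equation}

\begin{proposition}\label{key}
For every steady solution satisfying \eqref{sign} with $t_*<\infty$, the set $U$ is connected or empty.
\end{proposition}
\begin{proof}
Suppose that $U$ has two components $U_1\neq U_2$. For $x\in\mathcal C$ we have $g(y)\le C|y-x|^{3/4}$, hence $|Z_{c_*}(y)-Z_{c_*}(x)|\le C|y-x|^{5/2}$. So the compact set $\mathcal B=Z_{c_*}(\mathcal C)$ has length zero.

Choose $y_i\in\partial U_i$ with $g(y_i)>0$. The map $Z_{c_*}$ is a local diffeomorphism near $y_i$, and on $\mathcal A\cap\{P>c_*\}$. We may therefore assume that $Z_{c_*}(y_i)\notin\mathcal B$.

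\emph{Claim.} Along a sequence $c\uparrow c_*$, there are closures of $S_c$ on which $y_1$ and $y_2$ are joined by a path with the following properties. It has height at most $t_*$, the closure faces down along it, and its horizontal projection stays at a fixed positive distance from $\mathcal B$.

Suppose first that $P>c_*$ in $\mathcal A$. Use closures of type I, and a fixed path from $y_1$ to $y_2$ in $\mathcal A$ that avoids $Z_{c_*}^{-1}(\mathcal B)$.

In the other case, use base curves $\beta_c$ from Lemma \ref{base}(ii), with $Y_c(x^i(c))\in K_{\beta_c}$. By \eqref{three}, a subsequence of the $K_{\beta_c}$ converges to a convex body $K$.

Follow a path in $\mathcal A$ from $y_i$ to the first point $x$ on it where $P=c_*$. By the strong maximum principle there are points with $P=c$ that tend to $x$ as $c\uparrow c_*$. Since $\rho_{c_*}(u(x))>0$, Lemma \ref{base}(ii) shows that a fixed neighborhood of $x$ misses $D_{\beta_c}$ for all $c$ near $c_*$. Stop the path in this neighborhood, before $x$, and perturb it to avoid $Z_{c_*}^{-1}(\mathcal B)$.

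The new path meets $\beta_c$. Let $z_i(c)\in\partial K_{\beta_c}$ be the image of its first point on $\beta_c$. Along a subsequence, $z_i(c)\to z_i\in K\setminus\mathcal B$. For almost every interior point $z$ of $K$, both segments $[z,z_i]$ miss $\mathcal B$. Complete the path on the graph over $K_{\beta_c}$, above the segments $[z,z_i(c)]$. This proves the claim.

Let $t'>t_*$ be a regular value close to $t_*$, and take $c$ close to $c_*$ in the sequence. Extend the path at both ends along $\nabla u$, up to points $y_i'\in U_i$ at level $t'$. The closure still faces down along the extended path.

At a point of the closure with height at most $t'$ that does not face down, either the height is negative or $g^2\le2(B-c)$. Negative heights occur only in type I, where they lie below the path. Points of the second kind approach $\mathcal C$ as $t'\downarrow t_*$ and $c\uparrow c_*$. So their projections miss the projection of the path.

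Let $W$ be a filling, given by Lemma \ref{fill}. From each point of the path, move vertically upward into $W$. One cannot reach $\partial W$ from below at a point that faces down. So the vertical segments lift to $W$ up to height $t'$. Their endpoints form a path from $y_1'$ to $y_2'$ in the slice of $W$ at height $t'$. By (F1), $y_1'$ and $y_2'$ lie on the same streamline. This is impossible, since $U_1\ne U_2$.
\end{proof}

We will use the proposition in the following form. An arc through $x\in\mathcal C$ that otherwise lies in $\mathcal A$ can be shortened and completed to a Jordan curve in $\mathcal A\cup\{x\}$. Then $U$ lies on one side of this curve.

\begin{lemma}\label{saddle}
If $x\in\mathcal C$ and $\omega\le C|u-t_*|$ near $x$, then $u$ is constant near $x$.
\end{lemma}
\begin{proof}
Otherwise $u-t_*$ has at least four alternating sectors at $x$, by Hartman-Wintner. An arc through two negative sectors has points of $U$ on both sides.
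\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $t_i$ be the value of $u$ on $\partial E_i$, with $t_i=\infty$ if $E_i$ is a point vortex. Since $u$ is superharmonic, $u\ge t_i$ on $E_i$. If $t_i<\infty$, then $u>t_i$ somewhere in the interior of $E_i$, because the circulation is positive.

Suppose that $k\ge2$, and that $t_1$ is the smallest of the $t_i$. If $t_1<\infty$, then $\{u>t_1\}$ is disconnected. If $t_1=\infty$, then $\{u>t\}$ is disconnected for large $t$. But $\{u>t\}$ is connected for $t<t_*$, and also for $t=t_*$ by Proposition \ref{key}. Hence $t_*<t_1$.

The set $\{u<t_1\}$ is connected, by the minimum principle. On it $u$ is harmonic and not constant, and it contains $\mathcal C\ne\varnothing$. This contradicts Lemma \ref{saddle}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $t_*<\sup u$, so that $U\neq\varnothing$. At a boundary point of the interior of $\mathcal C$, the first alternative in \eqref{R} fails because $\Delta u=0$ there by continuity. The second fails by Lemma \ref{saddle}. So $\mathcal C$ has no interior. By Lemma \ref{saddle} again, the first alternative holds at every point of $\mathcal C$.

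Fix $x\in\mathcal C$, and let $f=\omega(x)>0$. Choose coordinates $(r,s)$ centered at $x$ with $u_{rs}(x)=0$ and $u_{ss}(x)<0$. The set $\{u\ge t_*\}$ is a decreasing intersection of discs, so it is connected, and it contains $U$. Hence $x$ is not an isolated point of it, and $u_{rr}(x)\ge0$.

Let $s=s(r)$ be the $C^1$ curve on which $u_s=0$. Put $h(r)=u(r,s(r))$. This is the local maximum of $u$ in $s$, it is of class $C^2$, and its critical points are stagnation points. We claim that
\begin{equation}\label{ridge}
h\ge t_*\quad\text{near } r=0 .
\end{equation}

Suppose not. Then $h''(0)=u_{rr}(x)=0$ and $u_{ss}(x)=-f$. Since $h$ has no critical value below $t_*$, we have $h<t_*$ and $h'\ne0$ on one side of $0$. On that side let $d=t_*-h(r)$. Then $h'^2\le2d\sup|h''|=o(d)$ as $r\to0$. At the two points $x^\pm=(r,s(r)\pm\sqrt d)$ we find
\[
t_*-u=\Big(1+\frac f2\Big)d+o(d),\qquad u_s=\mp f\sqrt d+o(\sqrt d),\qquad u_r=o(\sqrt d).
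\]
Therefore $P(x^\pm)-c_*=-fd+o(d)<0$, and $\nu(x^\pm)\to\pm e_s$.

In particular \eqref{three} is available. Apply Lemma \ref{base}(i) with $c=P(x^\pm)$ to the points $x^\pm$ and $x^i(c)$, and let $r\to0$. Since $Y_c(x^\pm)\to Z_{c_*}(x)$, the three limit points in \eqref{three} lie on the line through $Z_{c_*}(x)$ orthogonal to $e_s$. This contradiction proves \eqref{ridge} at every point of $\mathcal C$.

Near $x$, the $s$-axis lies in $\mathcal A\cup\{x\}$. Complete it to a Jordan curve in $\mathcal A\cup\{x\}$. Let $L$ be the part of $\{u\ge t_*\}$ on the side of this curve that does not contain $U$. Each point of $L$ is a local maximum at level $t_*$, so it lies in $\mathcal C$. By \eqref{ridge}, near each of its points $L$ coincides with the corresponding curve $s=s(r)$, and near $x$ it is one half of that curve. Thus $L\cup\{x\}$ is a compact one-manifold with exactly one boundary point, which is impossible.

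Hence there is no stagnation point below $\sup u$, and every level $0\le t<\sup u$ is a single streamline. This forces $l\le1$, and $\omega=F'(u)$ almost everywhere on $\{u<\sup u\}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} A. D. Alexandrov, A characteristic property of spheres, Ann. Mat. Pura Appl. 58 (1962), 303--315.
\bibitem{BCDT} D. Bartolucci, P. Cosentino, R. Dutta, P.-D. Thizy, Uniqueness of positive solutions of the planar Lane--Emden equation on bounded convex domains, arXiv:2612.01713.
\bibitem{CC} X. Cabr\'e, S. Chanillo, Stable solutions of semilinear elliptic problems in convex domains, Selecta Math. 4 (1998), 1--10.
\bibitem{CGPY} D. Cao, Y. Guo, S. Peng, S. Yan, Local uniqueness for vortex patch problem in incompressible planar steady flow, J. Math. Pures Appl. 131 (2019), 251--289.
\bibitem{CPY} D. Cao, S. Peng, S. Yan, Planar vortex patch problem in incompressible steady flow, Adv. Math. 270 (2015), 263--301.
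\bibitem{CW} D. Cao, G. Wang, Existence of steady multiple vortex patches to the vortex-wave system, arXiv:1805.02323.
\bibitem{CLPZZ} H.-G. Chen, P. Luo, S. Peng, F. Zhong, Y. Zhou, Uniqueness of positive solutions of the Lane--Emden equation in smooth convex planar domains, arXiv:2611.39692.
\bibitem{DP} L. De Pascale, The Morse--Sard theorem in Sobolev spaces, Indiana Univ. Math. J. 50 (2001), 1371--1386.
\bibitem{DGM} F. De Regibus, M. Grossi, D. Mukherjee, Uniqueness of the critical point for semi-stable solutions in $\mathbb R^2$, Calc. Var. Partial Differential Equations 60 (2021), 25.
\bibitem{GNN} B. Gidas, W.-M. Ni, L. Nirenberg, Symmetry and related properties via the maximum principle, Comm. Math. Phys. 68 (1979), 209--243.
\bibitem{GiT} D. Gilbarg, N. S. Trudinger, Elliptic Partial Differential Equations of Second Order, Springer, 2001.
\bibitem{GPSY} J. G\'omez-Serrano, J. Park, J. Shi, Y. Yao, Symmetry in stationary and uniformly rotating solutions of active scalar equations, Duke Math. J. 170 (2021), 2957--3038.
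\bibitem{GT} M. Grossi, F. Takahashi, Nonexistence of multi-bubble solutions to some elliptic equations on convex domains, J. Funct. Anal. 259 (2010), 904--917.
\bibitem{HNS} F. Hamel, N. Nadirashvili, Y. Sire, Convexity of level sets for elliptic problems in convex domains or convex rings: two counterexamples, Amer. J. Math. 138 (2016), 499--527.
\bibitem{HW} P. Hartman, A. Wintner, On the local behavior of solutions of non-parabolic partial differential equations, Amer. J. Math. 75 (1953), 449--476.
\bibitem{LM} C. Lacave, E. Miot, Uniqueness for the vortex-wave system when the vorticity is constant near the point vortex, SIAM J. Math. Anal. 41 (2009), 1138--1163.
\bibitem{LR} F. J. L\'opez, A. Ros, On embedded complete minimal surfaces of genus zero, J. Differential Geom. 33 (1991), 293--300.
\bibitem{MP} C. Marchioro, M. Pulvirenti, On the vortex-wave system, in: Mechanics, Analysis and Geometry: 200 Years after Lagrange, North-Holland, 1991, 79--95.
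\bibitem{Me} D. Meyer, A uniqueness theorem for the vortex-wave system with non-constant vorticity near the point vortex, arXiv:2608.29721.
\bibitem{PR} J. P\'erez, A. Ros, Some uniqueness and nonexistence theorems for embedded minimal surfaces, Math. Ann. 295 (1993), 513--525.
\bibitem{Sc} F. Schulz, Regularity Theory for Quasilinear Elliptic Systems and Monge--Amp\`ere Equations in Two Dimensions, Lecture Notes in Math. 1445, Springer, 1990.
\bibitem{Sm} P. Smyrnelis, Gradient estimates for semilinear elliptic systems and other related results, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015), 1313--1330.
\bibitem{Tr} M. Traizet, Hollow vortices and minimal surfaces, J. Math. Phys. 56 (2015), 083101.
\bibitem{T} B. Turkington, On steady vortex flow in two dimensions, I, II, Comm. Partial Differential Equations 8 (1983), 999--1030, 1031--1071.
\bibitem{WZ} G. Wang, B. Zuo, Location of concentrated vortices in planar steady Euler flows, arXiv:2101.06620.
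\bibitem{WZh} Y. Wang, W. Zhan, On the rigidity of the 2D incompressible Euler equations, arXiv:2307.00197.
\end{thebibliography}
\end{document}
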